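\documentclass[11pt]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\op}{\operatorname}
\newcommand{\Cay}{\op{Cay}}
\newcommand{\diam}{\op{diam}}
\newcommand{\gap}{\op{gap}}
\newcommand{\tr}{\op{tr}}
\newcommand{\GL}{\op{GL}}
\newcommand{\Out}{\op{Out}}
\newcommand{\End}{\op{End}}
\renewcommand{\Re}{\op{Re}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

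\subjclass[2020]{Primary: 20F65; Secondary: 05C25, 20D60, 11L07}

\begin{document}
\title{Sharp bounds for the diameter under a change of generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the largest diameter of a finite group $G$ that is an expander with respect to $k$ generators is $\exp\Theta(\sqrt{k\log|G|\log\log|G|})$, with no assumption on the structure of $G$. This improves a construction of Eberhard and Sabatini and answers their question about the optimal bound. More generally, among groups of order at most $N$ having diameter at most $d$ with respect to some $k$ generators, we find the logarithm of the largest diameter asymptotically for all superpolylogarithmic $d$. If $d=N^{o(1)}$ it is $(1+o(1))\sqrt{(k-1)\log N\log d}$.
\end{abstract}

\maketitle

\section{Introduction}

Two finite generating sets of a group define bi-Lipschitz equivalent word metrics. Along a sequence of finite groups the Lipschitz constant can be unbounded, and it is much less clear what survives a change of generators. Alon, Lubotzky, and Wigderson~\cite{ALW01} showed that expansion does not. Pyber and Szab\'o~\cite[Question~23]{PS13} asked whether expanding groups at least have polylogarithmic diameter with respect to all generating sets.

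Eberhard and Sabatini~\cite{ES26} recently showed that they need not. For suitable $p$, the groups $G=C_p^{n-1}\rtimes S_n$ are expanders for one bounded generating set and have diameter at least $\exp(\delta\sqrt{\log|G|})$ for another. The upper bound recorded in \cite{ES26} is $|G|^{o(1)}$, which comes from the work of Breuillard and Tointon~\cite{BT16}. Write $\diam(G,Y)$ for the diameter of $\Cay(G,Y)$, and $\diam(G)$ for its maximum over all generating sets $Y$.

\begin{question}[Eberhard \& Sabatini~\cite{ES26}]\label{ques}
How large can $\diam(G)$ be if $G$ is an expander with respect to a generating set of bounded size?
\end{question}

We answer this up to an absolute constant in the exponent, including the dependence on the number of generators.

\begin{theorem}\label{thMain}
There are absolute constants $c,C>0$ such that the following holds for every $k\ge2$.
\begin{enumerate}[\normalfont(a)]
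\item There are finite groups $G$ of arbitrarily large order with generating sets $X,Y$ such that $|X|\le k$, $|Y|\le C$, the graph $\Cay(G,X)$ is a $(c/k)$-expander, and
\[
\diam(G,Y)\ \ge\ \exp\left(c\sqrt{k\log|G|\log\log|G|}\right).
\]
\item If $G$ is any finite group that is an $\eps$-expander with respect to at most $k$ generators, and $|G|$ is large enough in terms of $\eps$, then
\[
\diam(G)\ \le\ \exp\left(C\sqrt{k\log|G|\log\log|G|}\right).
\]
\end{enumerate}
\end{theorem}

Part (b) is a special case of a comparison between two arbitrary generating sets, in which the main term is exact. Define
\[
\Phi_k(h,\ell)=\max_{n\ge1}\ \min\{h/n,\ a_n\ell\},\qquad a_n=\max\{k,(k-1)n\},
\]
where $n$ ranges over the integers. Then $\Phi_k(h,\ell)\le\sqrt{kh\ell}$, and for fixed $k\ge2$ we have $\Phi_k(h,\ell)\sim\sqrt{(k-1)h\ell}$ as $\ell/h\to0$.

\begin{theorem}\label{thCompare}
There is an absolute constant $C$ such that the following holds for all $k\ge2$, $h\ge3$ and $d\ge1$. Let $\mathcal G$ be the class of groups $G$ with $\log|G|\le h$ that have a generating set $X$ with $|X|\le k$ and $\diam(G,X)\le d$.
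\begin{enumerate}[\normalfont(a)]
\item Every $G\in\mathcal G$ satisfies
\[
\log\diam(G)\ \le\ \Phi_k(h,\log(2d+1))+C\sqrt{h\log h}.
\]
\item Some $G\in\mathcal G$ has a generating set $Y$ with $|Y|\le3$ and
\[
\log\diam(G,Y)\ \ge\ \Phi_k(h,\log d)-C\sqrt{kh\log h}.
\]
\end{enumerate}
\end{theorem}

Fix $k$ and let $N\to\infty$ and $\log d/\log\log N\to\infty$. Among groups of order at most $N$ having diameter at most $d$ for some $k$ generators, the largest value of $\log\diam(G)$ is then asymptotic to $\Phi_k(\log N,\log d)$. For $d=N^{o(1)}$ the largest diameter is therefore
\[
\exp\left((1+o(1))\sqrt{(k-1)\log N\log d}\right).
\]
The theorem also covers the almost flat groups of \cite{BT16}. For instance, if $k=2$ and $d=N^{1/10}$ then the largest diameter is $N^{3/10+o(1)}$.

Eberhard, Maini, Sabatini, and Tracey~\cite{EMST26} bound $\diam(G)$ in terms of the exponents of the abelian normal sections and the diameters of the composition factors. Like them, we treat the quotient by the soluble radical first and then descend the derived series. Exponents are too crude for our purpose, and we show instead that an abelian section responsible for a large diameter gives an action on a flat torus of small dimension. This extends the rectification argument of \cite{BLR98} that is mentioned in \cite{ES26}. To avoid any hypothesis on the composition factors, we prove the following.

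\begin{theorem}\label{thSimple}
Every nonabelian finite simple group satisfies $\diam(G)\le\exp(O(\sqrt{\log|G|}))$.
\end{theorem}

Much better bounds are known for alternating groups~\cite{HS14} and in bounded rank~\cite{BGT11,PS16}. For classical groups of dimension $n$ over $\F_q$, however, the general bound $q^{O(n\log^2n)}$ of \cite{HMPQ19} is too weak for Theorem~\ref{thMain}(b), and Theorem~\ref{thSimple} replaces it by $\exp(O(n\sqrt{\log q}))$.

The proof of Theorem~\ref{thSimple} does not use the classification of finite simple groups. It belongs to the circle of ideas around Gromov's theorem in which an almost harmonic cocycle is shown to be almost finite-dimensional~\cite{Kle10,LM08,ST10,Oza18}. We estimate the dimension by a touching argument of Alexandrov--Bakelman--Pucci type, and then shrink elements by commutators, as in the theorems of Jordan and Bieberbach (compare also \cite{CHL21}). For recent quantitative work in this area see \cite{JT26} and \cite{EM26}. We have not seen the latter, which may overlap with Section~\ref{secSimple}.

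The groups in Theorem~\ref{thMain}(a) are semidirect products, as in \cite{ALW01,ES26}, and we use the switching argument of \cite{ES26}. The difference is that the module $\F_p$ in each coordinate is replaced by a tensor power of a two-dimensional representation of the Clifford group. As for the Barnes--Wall lattices~\cite{BW59}, orbits in this representation generate a long chain of lattices. The length of the chain is the source of the factor $\log\log|G|$.

\begin{remark}
When $d$ is polylogarithmic, the error terms in Theorem~\ref{thCompare} have the same order as the main term. In that range Theorem~\ref{thMain} gives the order of magnitude of $\log\diam(G)$, but we do not determine the best constant.
\end{remark}

\section{Preliminaries}

Implied constants are absolute. Given a generating set $Y$, we write $|g|$ for word length and $B(r)$ for the ball of radius $r$. The graph $\Cay(G,Y)$ has degree $2|Y|$, and $\gap(G,Y)$ is the difference between the two largest eigenvalues of its normalized adjacency matrix. It is an \emph{$\eps$-expander} if $\gap(G,Y)\ge\eps$. We use $g^x=x^{-1}gx$, $[g,x]=g^{-1}g^x$ and $e_p(x)=\exp(2\pi ix/p)$.

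\begin{lemma}\label{lemBasics}
Let $G=\gen Y$.
\begin{enumerate}[\normalfont(1)]
\item A normal subgroup $N$ of finite index is generated by its elements of length at most $2\diam(G/N,Y)+1$.
\item If $G$ is finite, the normal closure of $g$ is generated by the $g^x$ with $|x|\le\log_2|G|$.
\item If $G$ is finite, then $\diam(G,Y)=O(\log|G|/\sqrt{\gap(G,Y)})$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) is Schreier's lemma and (3) is due to Alon and Milman~\cite{AM85}. For (2), the subgroups $\gen{g^x:|x|\le i}$ increase strictly with $i$ until they become normal; compare \cite[Section~3]{EMST26}.
\end{proof}

The \emph{Kazhdan constant} $\kappa(G,S)$ is the infimum of $\max_{s\in S}\|\pi(s)\xi-\xi\|$ over unit vectors $\xi$ in unitary representations $\pi$ without nonzero invariant vectors. We quote the following from \cite[Lemmas~2.1, 2.2, 3.2 and Proposition~3.4]{ES26}.

\begin{lemma}\label{lemKaz}
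Let $G$ be finite and $S\subseteq G$.
\begin{enumerate}[\normalfont(1)]
\item $\gap(G,S)\ge\kappa(G,S)^2/(2|S|)$.
\item $\kappa(G,G)\ge\sqrt2$. If every element of $T$ has $S$-length at most $r$, then $\kappa(G,S)\ge\kappa(G,T)/r$.
\item If $H\le G$ then $\kappa(G,S)\ge\frac12\kappa(G,S\cup H)\,\kappa(H,S\cap H)$.
\item If $G=N\rtimes H$, $S\subseteq N$ and $T\subseteq H$, then $\kappa(G,S\cup T)\ge\frac{\sqrt2}{48}\kappa(N,S^H)\,\kappa(H,T)$.
\end{enumerate}
\end{lemma}

A list of elements of an abelian group is \emph{dissociated} if no nontrivial combination with coefficients in $\{0,\pm1\}$ vanishes. We will also use the standard volume bound: in an $n$-dimensional normed space, a $\rho$-separated subset of a ball of radius $R$ has at most $(1+2R/\rho)^n$ elements.

\section{Diameters of simple groups}\label{secSimple}

In this section $G$ is a finite group, $h=\log|G|$ exceeds a suitable absolute constant, $Y$ is a generating set with $|Y|\le\log_2|G|$, and $\lambda=\gap(G,Y)$. Let $y$ be a uniformly random member of the multiset $Y\sqcup Y^{-1}$, which has at most $3h$ members. Let $W_i$ be a product of $i$ independent copies of $y$.

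Let $\pi$ be the regular representation on the space of real functions of mean zero. Choose a unit vector $\xi$ with $\E\,\pi(y)\xi=(1-\lambda)\xi$, and put
\[
b(g)=\frac{\pi(g)\xi-\xi}{\sqrt{2\lambda}}.
\]
Then $b(xg)=b(x)+\pi(x)b(g)$ and $\E\|b(y)\|^2=1$. In particular $\|b(g)\|\le\sqrt{3h}\,|g|$.

\subsection{An almost invariant subspace}

Define positive semidefinite operators
\[
M_1=\E\,b(y)b(y)^{\mathsf T},\qquad M_j=\sum_{i=0}^{j-1}\E\,\pi(W_i)M_1\pi(W_i)^{-1}.
\]

\begin{lemma}\label{lemDet}
Let $t\ge h$ be an integer with $\lambda\le t^{-60}$, and let $s=t^7$. Then
\[
\det(1+t^6M_s)\le|B(t^{62})|^3.
\]
\end{lemma}
\begin{proof}
Let $\eta=t^{-30}$ and let $\gamma$ be a standard Gaussian vector. By a union bound, with probability at least $1/2$ we have
\begin{equation}\label{eqGauss}
|\gen{\gamma,b(x)-b(x')}|\le3\sqrt h\,\|b(x)-b(x')\|\qquad(x,x'\in G).
\end{equation}
Assume this, and let $x\in G$ minimize
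\[
\Psi(x)=\eta|x|+\eta\|b(x)\|^2-\gen{\gamma,b(x)}.
\]
From $\Psi(x)\le\Psi(1)=0$ we get $\|b(x)\|\le3\sqrt h/\eta$ and $|x|\le9h/(4\eta^2)\le t^{62}$. Put
\[
q_x=\pi(x)^{-1}(\gamma-2\eta b(x)),\qquad f(g)=\gen{q_x,b(g)}.
\]
Expanding $\Psi(xg)\ge\Psi(x)$ gives
\[
f(g)\le\eta|g|+\eta\|b(g)\|^2\le\sigma:=4\eta hs^2\qquad(g\in B(s)).
\]
Also $f(g)-f(g')=\gen{\gamma-2\eta b(x),b(xg)-b(xg')}$, so \eqref{eqGauss} gives
\[
|f(g)-f(g')|\le9\sqrt h\,\|b(g)-b(g')\|.
\]
Hence $f$ changes by at most $16h$ along an edge. The mean of $b$ over $G$ is $-\xi/\sqrt{2\lambda}$ and $\|b(g)\|\le2/\sqrt{2\lambda}$, so the same inequality gives $|\gen{q_x,\xi}|\le18\sqrt h$. Thus for $i\le s$,
\[
|\E f(W_i)|=\frac{1-(1-\lambda)^i}{\sqrt{2\lambda}}\,|\gen{q_x,\xi}|\le13s\sqrt{h\lambda}\le\sigma.
\]
Since $f(W_i)\le\sigma$, it follows that $\E|f(W_i)|\le3\sigma$. Therefore
\[
\gen{M_sq_x,q_x}=\sum_{i<s}\E\big(f(W_{i+1})-f(W_i)\big)^2\le s\cdot16h\cdot6\sigma\le384t^{-7}\le t^{-6}.
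\]

So with probability at least $1/2$, some $x\in B(t^{62})$ satisfies $t^6\gen{M_sq_x,q_x}\le1$. On the other hand, for each fixed $x$ the vector $q_x$ is a translate of a standard Gaussian, so this inequality has probability at most
\[
e^{1/2}\,\E\exp\big(-t^6\gen{M_sq_x,q_x}/2\big)\le e^{1/2}\det(1+t^6M_s)^{-1/2}.
\]
A union bound gives $\det(1+t^6M_s)\le4e|B(t^{62})|^2\le|B(t^{62})|^3$.
\end{proof}

\begin{lemma}\label{lemProj}
Let $t\ge h$ be an integer with $\lambda\le t^{-60}$. There is an orthogonal projection $P$ of rank at most $3\log|B(t^{62})|/\log t$ such that, for all $y\in Y\cup Y^{-1}$,
\[
\|\pi(y)P-P\pi(y)\|\le1/t,\qquad\|(1-P)b(y)\|\le1/t.
\]
\end{lemma}
\begin{proof}
Put $s=t^7$, $\omega=3\log|B(t^{62})|\le3h$ and $N_j=1+t^6M_j$. These operators increase with $j$, and $\E\,\pi(y)N_j\pi(y)^{-1}\le N_{j+1}$. By Lemma~\ref{lemDet} there is $1\le j<s$ with $\log\det(N_j^{-1}N_{j+1})\le\omega/(s-1)$. The eigenvalues of $N_j^{-1}N_{j+1}$ are at least $1$, so
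\begin{equation}\label{eqTrace}
\E\tr\big(N_j^{-1}\pi(y)N_j\pi(y)^{-1}-1\big)\le\tr(N_j^{-1}N_{j+1}-1)\le7h/s.
\end{equation}
Let $(e_a)$ be an orthonormal eigenbasis of $N_j$, with eigenvalues $\nu_a\ge1$. Note that $\sum_a\log\nu_a\le\omega$. The matrix $p_{aa'}=\E\gen{\pi(y)e_a,e_{a'}}^2$ is symmetric and stochastic, so the left side of \eqref{eqTrace} equals $\sum p_{aa'}(\cosh\log(\nu_a/\nu_{a'})-1)$. Hence
\[
\sum_{a,a'}p_{aa'}(\log\nu_a-\log\nu_{a'})^2\le14h/s.
\]

At most $\omega/\log t\le h-1$ of the $\nu_a$ are at least $t$. So $(\log t,\log t+1)$ has an open subinterval of length $1/h$ containing no $\log\nu_a$. Let $P$ project onto the span of the $e_a$ for which $\log\nu_a$ lies above this subinterval. Its rank is at most $\omega/\log t$, and
\[
\E\|\pi(y)P-P\pi(y)\|_{\rm HS}^2\le14h^3/s.
\]
Using $M_1\le M_j$ and $\nu-1\le\nu\log\nu$, we also have
\[
\E\|(1-P)b(y)\|^2\le\tr((1-P)M_j)\le t^{-6}\sum_{\nu_a\le et}(\nu_a-1)\le e\,\omega t^{-5}.
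\]
Each value of $y$ has probability at least $1/(3h)$, and both claims follow.
\end{proof}

\subsection{The worst generating set}

Now let $G$ be nonabelian simple, and choose $Y$ to minimize $\lambda$ among generating sets of size at most $\log_2|G|$. Then
\begin{equation}\label{eqExtremal}
\{g\in G:\|b(g)\|<1\}\quad\text{does not generate }G.
\end{equation}
Otherwise this set contains a minimal generating set $Z$. It has $|Z|\le\log_2|G|$, and the Rayleigh quotient of $\xi$ shows that $\gap(G,Z)<\lambda$.

\begin{lemma}\label{lemGrowth}
If $r\ge h$ is an integer and $\lambda\le r^{-300}$, then
\[
\log|B(r)|\le2\left(\frac{\log|B(r^{310})|}{\log r}\right)^2.
\]
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lemProj} with $t=r^5$, and let $n$ be the rank of $P$. It suffices to show that $|B(r)|\le21^{n^2}$.

For $g\in B(r^2)$, summing along a word for $g$ gives
\[
\|\pi(g)P-P\pi(g)\|\le r^{-3},\qquad\|b(g)\|\le2r^{5/2},\qquad\|(1-P)b(g)\|\le2r^{-1/2}.
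\]
Put $\alpha(g)=\|(\pi(g)-1)P\|$. For $g,x\in B(r^2)$ we then have
\begin{align}
\alpha(g^x)&\le\alpha(g)+2r^{-3},\label{eqConj}\\
\alpha([g,x])&\le2\alpha(g)\alpha(x)+4r^{-3},\label{eqComm}\\
\|b([g,x])\|&\le2r^{5/2}(\alpha(g)+\alpha(x))+8r^{-1/2}.\label{eqCommb}
\end{align}
Indeed $[g,x]=(xg)^{-1}gx$, so the last two follow by inserting $P+(1-P)$ in the identities
\begin{align*}
\pi(gx)-\pi(xg)&=(\pi(g)-1)(\pi(x)-1)-(\pi(x)-1)(\pi(g)-1),\\
b(gx)-b(xg)&=(\pi(g)-1)b(x)-(\pi(x)-1)b(g).
\end{align*}

Suppose that $|B(r)|>21^{n^2}$. By the volume bound there are distinct $g,g'\in B(r)$ with $\|P(\pi(g)-\pi(g'))P\|\le1/10$. Then $g_0=g^{-1}g'$ is nontrivial, $|g_0|\le2r$, and $\alpha(g_0)\le1/8$.

Given $g_i\ne1$, its conjugates by elements of $B(2r)$ generate $G$, by Lemma~\ref{lemBasics}(2). As $Z(G)=1$, we can choose $x_i\in B(2r)$ such that
\[
g_{i+1}=[g_i,g_i^{x_i}]\ne1.
\]
Then $|g_{i+1}|\le4|g_i|+8r$, so $|g_i|\le5r\cdot4^i$. Let $m=\lceil\log_2(3\log_2r)\rceil$. For $i\le m$ we have $|g_i|=O(r\log^2r)$, so \eqref{eqConj} and \eqref{eqComm} apply and give inductively
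\[
\alpha(g_{i+1})\le\max\{4\alpha(g_i)^2,\ 10r^{-3}\}.
\]
Hence $\alpha(g_m)\le10r^{-3}$. For $x\in B(2r)$, the element $g_{m+1}^x$ is a commutator of two elements of $B(r^2)$ on which $\alpha\le12r^{-3}$. By \eqref{eqCommb},
\[
\|b(g_{m+1}^x)\|\le56r^{-1/2}<1.
\]
These conjugates generate $G$, contrary to \eqref{eqExtremal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thSimple}]
Let $u(r)=2\cdot310^4\log|B(r)|/(\log r)^2$, so that the conclusion of Lemma~\ref{lemGrowth} reads $u(r)\le u(r^{310})^2$. Put $r_0=\lceil h\rceil$ and $r_{i+1}=r_i^{310}$, and let $i$ be least with $\lambda>r_i^{-300}$. Since $u(r_0)\ge(\log r_0)^{-2}$, we obtain
\[
u(r_i)\ge(\log r_0)^{-2/2^i}.
\]
If $2^i\ge\log\log r_0$ then $u(r_i)\ge e^{-2}$, and $\log|B(r_i)|\le h$ gives $\log r_i=O(\sqrt h)$. Otherwise $\log r_i\le(\log\log r_0)^9\log r_0=O(\sqrt h)$. In both cases $\lambda\ge\exp(-O(\sqrt h))$. Every generating set contains one of size at most $\log_2|G|$, so Lemma~\ref{lemBasics}(3) finishes the proof.
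\end{proof}

\subsection{Groups with trivial soluble radical}

Here we use two consequences of the classification. The first is that $|\Out(T)|=O(\log|T|)$ for nonabelian simple $T$; see the tables in \cite[Section~5.1]{KL90}. The second is the theorem of Babai and Seress~\cite{BS92} that every permutation group of degree $m$ has diameter at most $\exp((1+o(1))\sqrt{m\log m})$.

\begin{lemma}\label{lemRadical}
Let $h\ge3$. If $\log|G|\le h$ and $G$ has no nontrivial soluble normal subgroup, then $\log\diam(G)=O(\sqrt{h\log h})$.
\end{lemma}
\begin{proof}
Let $N=T_1\times\dots\times T_m$ be the socle. Then $G/N$ embeds in $\Out(N)$, which acts faithfully on $\sum_i|\Out(T_i)|=O(h)$ points. So $\log\diam(G/N)=O(\sqrt{h\log h})$. By Lemma~\ref{lemBasics}(1) and Theorem~\ref{thSimple}, it remains to show that $\diam(N)=O(m^3D^2)$, where $D=\max_i\diam(T_i)$.

This is also from \cite{BS92}, and we recall the argument. Fix a generating set of $N$ and an index $i$. For each $j\ne i$, Schreier's lemma gives an element of length at most $2D+1$ that is trivial in coordinate $j$ but not in coordinate $i$. Combine these elements in a balanced binary tree of commutators. At each step, conjugate one entry by an element of length at most $D$ so that coordinate $i$ stays nontrivial. The result is a nontrivial element of $T_i$ of length $O(m^2D)$. Its conjugates by elements of length at most $D$ generate $T_i$, so every element of $T_i$ has length $O(m^2D^2)$.
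\end{proof}

\section{Diameters of abelian extensions}

\subsection{Actions on tori}

Let $\T=\R/\Z$, and let $\|\theta\|_\T$ be the distance from $\theta$ to $0$.

\begin{lemma}\label{lemChar}
Let $V=\gen\Omega$ be a nontrivial finite abelian group. There is a nonzero homomorphism $w\colon V\to\T$ with $\|w(v)\|_\T=O(\log^2|V|/\diam(V,\Omega))$ for all $v\in\Omega$.
\end{lemma}
\begin{proof}
Let $\Omega_0$ be a maximal dissociated subset of $\Omega$. Then $|\Omega_0|\le\log_2|V|$, and each element of $\Omega$ is a $\{0,\pm1\}$-combination of $\Omega_0$. The eigenvectors of $\Cay(V,\Omega_0)$ are characters. So by Lemma~\ref{lemBasics}(3), some $w\ne0$ has root mean square $O(\log|V|/\diam(V,\Omega))$ on $\Omega_0$. Now apply the Cauchy--Schwarz and triangle inequalities.
\end{proof}

\begin{lemma}\label{lemCount}
If $u_1,\dots,u_n\in\R^Q$ are linearly independent and $\|u_i\|_\infty\le\beta$, then their images in $\T^Q$ generate a group of order at least $(n\beta)^{-n}$.
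\end{lemma}
\begin{proof}
The sums $\sum m_iu_i$ with integers $0\le m_i<1/(n\beta)$ are distinct, and any two differ by less than $1$ in each coordinate.
\end{proof}

\begin{proposition}\label{propAbelian}
Let $G\in\mathcal G$ be as in Theorem~\ref{thCompare}, let $Y$ generate $G$, and let $V$ be an abelian normal subgroup. Put
\[
D=\diam(G,Y),\qquad r=\max\{1,\diam(G/V,Y)\},\qquad\rho=\sqrt{h/\log h}.
\]
Then at least one of the following holds:
\begin{enumerate}[\normalfont(i)]
\item $\log D\le\log r+\rho^{-1}\log|V|+O(\log h)$;
\item $\log D\le\Phi_k(h,\log(2d+1))+O(\sqrt{h\log h})$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume $V\ne1$. The set $\Omega=V\cap B(3r)$ generates $V$, and $D\le4r\diam(V,\Omega)$. By Lemma~\ref{lemChar} there is a nonzero $w\colon V\to\T$ with
\[
\|w(v)\|_\T\le\delta:=C_1h^2r/D\qquad(v\in\Omega),
\]
where $C_1$ is absolute. If (i) fails for a suitable implied constant, then
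\begin{equation}\label{eqDelta}
\delta\le|V|^{-1/\rho}/(6h).
\end{equation}
We assume this and prove (ii).

\emph{Lifting a cocycle.} Let $Q=G/V$, and let $G$ act on $\R^Q$ and $\T^Q$ by $(gf)(q)=f(qg)$. Choose a section $\sigma\colon Q\to B(r)$ with $\sigma(1)=1$, and define
\[
c(g)(q)=w\big(\sigma(q)\,g\,\sigma(qg)^{-1}\big).
\]
Then $c\colon G\to\T^Q$ is a cocycle, that is, $c(gg')=c(g)+gc(g')$. It is nonzero on $V$, and all coordinates of $c(g)$ are within $\delta$ of $0$ when $|g|\le r$.

Let $F$ be the free group on $Y$. Lift each $c(y)$ to $[-\delta,\delta]^Q$ and extend to a cocycle $\tilde c\colon F\to\Q^Q$ lifting $c$. Induction on length shows that $\|\tilde c(g)\|_\infty\le\delta$ for $|g|\le r$: at each step the coordinates have modulus at most $2\delta<1-\delta$ and lie within $\delta$ of an integer. Hence
\begin{equation}\label{eqLift}
\|\tilde c(g)\|_\infty\le\delta\lceil|g|/r\rceil\qquad(g\in F).
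\end{equation}

Let $L=\ker(F\to Q)$, and let $E\le\R^Q$ be the real span of $\tilde c(L)$. This is a nonzero $G$-invariant subspace, since $\tilde c(gzg^{-1})=g\tilde c(z)$ for $z\in L$. Moreover $E\cap\Z^Q$ is a lattice in $E$. Let $n=\dim E$ and let $H$ be the image of $G$ in $\GL(E)$.

\emph{The dimension is small.} On $L$ the map $\tilde c$ is a homomorphism, and $L$ is generated by words of length at most $3r$. So $E$ is spanned by vectors of supremum norm at most $3\delta$ whose images in $\T^Q$ lie in the group $c(V)$. If $n>\rho$, apply Lemma~\ref{lemCount} to $m=\lfloor\rho\rfloor+1\le2h$ of them. By \eqref{eqDelta} this gives $|V|\ge|V|^{m/\rho}$, which is absurd. So $n\le\rho$. By Minkowski's theorem~\cite{Min87}, a finite subgroup of $\GL_n(\Z)$ has order at most $(2n)!$, and therefore
\begin{equation}\label{eqH}
\log|H|=O(\sqrt{h\log h}).
\end{equation}

\emph{There are many translations.} Modulo $E$, the cocycle $\tilde c$ factors through the finite group $Q$, so it is a coboundary. Choose $u\in\R^Q$ such that $\tilde c_0(g)=\tilde c(g)-(gu-u)$ lies in $E$ for all $g\in F$. Reducing modulo $\Z^Q$ gives a cocycle $c_0$ on $G$ with values in the torus $E/(E\cap\Z^Q)$.

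Let $G_0$ and $L_0$ be the kernels of $G\to H$ and $F\to H$. The restrictions of $c_0$ and $\tilde c_0$ to these subgroups are homomorphisms. Put $A=c_0(G_0)$. For $z\in L_0$, applying \eqref{eqLift} to $z^j$ and letting $j\to\infty$ gives
\[
\|\tilde c_0(z)\|_\infty\le\delta|z|/r.
\]
The group $L_0$ is generated by words of length at most $2|H|$, and $\tilde c_0(L_0)\supseteq\tilde c(L)$ spans $E$. By Lemma~\ref{lemCount},
\begin{equation}\label{eqLower}
\Delta^n\le|A|\le e^h,\qquad\text{where}\quad\Delta=\frac r{2n\delta|H|}=\frac D{2C_1nh^2|H|}.
\end{equation}

\emph{Counting with the other generators.} Write $X=\{x_1,\dots,x_k\}$, allowing repetitions. Let $R$ be the $\Z$-span of $H$ in $\End(E)$, with the Euclidean operator norm. Every nonzero $\alpha\in R$ has norm at least $1$. Otherwise the powers of the self-adjoint operator $\alpha^*\alpha\in R$ would tend to zero while preserving a lattice, forcing $\alpha=0$.

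Write $g\in G_0$ as a word of length at most $d$ in $X$. Expand this word by the cocycle identity, both for $c_0$ and for the cocycle $g\mapsto g-1\in R$. We obtain $\alpha_1,\dots,\alpha_k\in R$ of norm at most $d$ with
\[
c_0(g)=\sum_i\alpha_ic_0(x_i),\qquad\sum_i\alpha_i(x_i-1)=0.
\]
Let $R_\R$ be the real span of $R$. The image of the map $R_\R^k\to R_\R$, $(\alpha_i)\mapsto\sum\alpha_i(x_i-1)$, is the span of all $g-1$, a two-sided ideal of codimension at most $1$.

We claim that the kernel has dimension at most $na_n$. If $n=1$, its dimension is at most $k$. If $n\ge2$ and $R_\R=\End(E)$, the ideal is nonzero and hence everything, so the dimension is $(k-1)n^2$. Otherwise the dimension is at most $(k-1)(n^2-1)+1\le(k-1)n^2$. This proves the claim, and the volume bound for the norm $\max_i\|\alpha_i\|$ gives
\[
|A|\le(2d+1)^{na_n}.
\]
With \eqref{eqLower} this yields $\log\Delta\le\min\{h/n,\ a_n\log(2d+1)\}$. Now (ii) follows from \eqref{eqH}.
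\end{proof}

\subsection{The upper bounds}

\begin{proof}[Proof of Theorem~\ref{thCompare}(a)]
Let $S$ be the soluble radical of $G$. Its derived length $m$ is $O(\log h)$, by \cite{Gla89}. Fix a generating set $Y$ and put $D_i=\max\{1,\diam(G/S^{(i)},Y)\}$. By Lemma~\ref{lemRadical}, $\log D_0=O(\sqrt{h\log h})$.

For $1\le i\le m$, apply Proposition~\ref{propAbelian} to $G/S^{(i)}\in\mathcal G$ with $V=S^{(i-1)}/S^{(i)}$. Let $j$ be the last index at which (ii) holds, or $j=0$ if there is none. Summing (i) over $i>j$ gives
\[
\log D_m\le\log D_j+h/\rho+O(\log^2h).
\]
As $h/\rho=\sqrt{h\log h}$, this is the required bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thMain}(b)]
Put $h=\log|G|$. By Lemma~\ref{lemBasics}(3) we may take $d=O(h/\sqrt\eps)$, so $\log(2d+1)\le2\log h$ for large $h$. Apply Theorem~\ref{thCompare}(a) and the inequality $\Phi_k(h,\ell)\le\sqrt{kh\ell}$.
\end{proof}

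\subsection{Sharpness of the main term}

\begin{proof}[Proof of Theorem~\ref{thCompare}(b)]
Let $n$ attain the maximum in $\Phi=\Phi_k(h,\log d)$. We may assume $\Phi\ge C\sqrt{kh\log h}$ with $C$ large, since otherwise $G=C_2$ will do. Then $h$ is large. Also $n\le h/\Phi$, so $a_n\log h\le\sqrt{kh\log h}$ and $kn^2\le h$. Choose a prime $p$ with
\[
0\le\Phi-5a_n\log h-\log p\le\log2,
\]
and put $m=\lceil p^{1/a_n}\rceil$. Then $p>2n$, $(4p)^n\le e^h$ and $m\le2d/h^5$. Every element of $\F_p$ is a sum of at most $a_nm$ terms from the list
\begin{equation}\label{eqDigits}
1,\ m,\ \dots,\ m^{a_n-1}.
\end{equation}

If $n=1$, take $G=\F_p$, let $X$ be this list, and let $Y=\{1\}$.

If $n\ge2$, take $G=\F_p^n\rtimes(C_2\wr C_n)$, which has order at most $(4p)^n$. Let $\tau$ be the cyclic shift and let $s$ change the sign of the first coordinate. Define $X=\{x_1,\dots,x_k\}$ by
\[
x_1=(v_0,\tau),\qquad x_2=(v_1,s),\qquad x_{l+1}=(v_l,1)\quad(2\le l\le k-1),
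\]
where $v_0$ is a constant vector and $v_1$ has first coordinate zero. Then
\[
x_1^n=nv_0,\qquad x_2^2=2v_1,\qquad x_3,\ \dots,\ x_k
\]
are translations. Between them they have $1+(n-1)+(k-2)n=a_n$ coordinates that we may prescribe freely. Let these coordinates be the entries of \eqref{eqDigits} divided by $2$.

Let $z$ be one of these translations. Conjugating by a power of $x_1$, taking a commutator with $x_2$, and conjugating again produces any $\pm2z_ie_j$ as a word of length $O(n)$. Hence every translation has length $O(n^2a_nm)$. The quotient $C_2\wr C_n$ has diameter $O(n)$ for $\{\tau,s\}$, so $\diam(G,X)=O(kn^3m)\le d$. Finally let $Y=\{\tau,s,e_1\}$.

In both cases $G\in\mathcal G$. A word of length $D$ in $Y$ moves the origin to a vector with coordinates in $[-D,D]$. So $\diam(G,Y)\ge(p-1)/2$, as required.
\end{proof}

\section{Expansion in semidirect products}

\subsection{The construction}

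Let $P_1,P_2,P_3$ be the Pauli matrices, let $\varpi=1+i$, and put
\[
Q_a=(P_a+i)/\varpi,\qquad K=\gen{Q_1,Q_2,Q_3}.
\]
Each $Q_a$ has square $P_a$ and determinant $i$, and normalizes the finite irreducible group $\gen{P_1,P_2,P_3}$. So $K$ is finite. Since $\Z[i]$ is a principal ideal domain, we may change basis so that $K\le\GL_2(\Z[i])$.

Fix $l\ge1$, and let $j$ be a multiple of $10$ that is large in terms of $l$. Put $n=2^j$ and $m=n^2$. The groups $H=K^j$ and $K\wr S_j$ act on $\Z[i]^n=(\Z[i]^2)^{\otimes j}$ by matrices with entries of modulus $n^{O(1)}$. Choose a prime $p\equiv1\pmod4$ with
\begin{equation}\label{eqp}
\tfrac12\exp(ljmn/480)\le p\le\exp(ljmn/480).
\end{equation}
Reducing modulo a prime of $\Z[i]$ above $p$, we let these groups act on row and column vectors over $\F_p$. The following estimate is proved in Section~\ref{secSums}.

\begin{proposition}\label{propSum}
There are row vectors $z_1,\dots,z_{lm}\in\F_p^n$ such that every nonzero column vector $u\in\F_p^n$ satisfies
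\[
\phi(u):=\frac1{lm|H|}\sum_{a=1}^{lm}\sum_{g\in H}\Re e_p(z_agu)\le\frac12.
\]
\end{proposition}

Let $V$ be the space of $4m$-tuples of row vectors in $\F_p^n$ with sum zero, and put
\[
\Gamma=(K\wr S_j)\times S_{4m},\qquad G=V\rtimes\Gamma.
\]
Here $K\wr S_j$ acts diagonally and $S_{4m}$ permutes the entries.

\begin{lemma}\label{lemGamma}
There is $T\subseteq\Gamma$ with $|T|=O(1)$ and $\kappa(\Gamma,T)\gg1$.
\end{lemma}
\begin{proof}
For $g\in K$ and $A\subseteq\{1,\dots,j\}$, let $g_A\in K^j$ equal $g$ on $A$ and $1$ elsewhere. Let $S$ consist of the elements $g_{\{1\}}$ and $g_{\{1,\dots,j/2\}}$ for $g\in K$.

If $A,A'$ are disjoint and of equal size, enlarge both by a common set to size $j/2$. This shows that $g_Ag_{A'}^{-1}$ is a product of two elements of $S^{S_j}$. Now split an arbitrary $A$ into $e=|K|$ equal parts $A_1,\dots,A_e$ and fewer than $e$ singletons. Since
\[
g_{A_1\cup\dots\cup A_e}=\prod_{a=2}^eg_{A_a}g_{A_1}^{-1},
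\]
every $g_A$ has bounded length in $S^{S_j}$. The same then holds for every element of $K^j$, so $\kappa(K^j,S^{S_j})\gg1$. By Kassabov's theorem~\cite{Kas07}, symmetric groups have generating sets of bounded size with $\kappa\gg1$. Apply Lemma~\ref{lemKaz}(4) twice.
\end{proof}

\subsection{Reduction to the exponential sum estimate}

Divide the $z_a$ into $l$ batches of size $m$. Each batch gives an element of $V$, whose entries are the members of the batch, their negatives, and $2m$ zeros, in that order. Let $S\subseteq V$ consist of these $l$ elements, and put $X=S\cup T$.

The nontrivial characters of $V$ are $v\mapsto e_p(\sum_av_aw_a)$, where $w=(w_a)$ is a nonconstant tuple of column vectors. For uniformly random $v\in S$, $g\in H$ and $\sigma\in S_{4m}$, let
\[
\lambda_w=\E\,e_p\Big(\sum_av_{\sigma(a)}gw_a\Big).
\]
To bound $\lambda_w$ we may assume that $u=w_1-w_2\ne0$. As in \cite[Lemma~4.2]{ES26}, pair $\sigma$ with $\sigma\circ(1\,2)$ and apply Cauchy--Schwarz:
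\[
|\lambda_w|^2\le\frac12+\frac12\,\E\Re e_p\big((v_{\sigma(1)}-v_{\sigma(2)})gu\big).
\]
With probability at least $1/2$, exactly one of $\sigma(1),\sigma(2)$ is among the last $2m$ positions. Conditional on this, the expectation on the right is $\phi(u)\le1/2$. Hence $|\lambda_w|^2\le7/8$.

Decomposing a representation of $V$ into characters, we get $\kappa(V,S^\Gamma)^2\ge2(1-\sqrt{7/8})$. By Lemmas~\ref{lemKaz}(4) and~\ref{lemGamma},
\begin{equation}\label{eqKappa}
\kappa(G,X)\gg1,\qquad|X|\le l+k_0,
\end{equation}
where $k_0$ is an absolute constant.

Next let $v_0=(e_1,-e_1,0,\dots,0)\in V$ and $Y=T\cup\{v_0\}$. Tensor products of Pauli matrices and the identity span the full matrix algebra over $\F_p$, so $Y$ generates $G$. An element of $V$ of length at most $D$ is a sum of at most $D$ vectors from $\pm v_0^\Gamma$. Its first coordinate is therefore the reduction of a Gaussian integer of modulus at most $Dn^{O(1)}$. All $p$ residues must occur, so
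\[
\diam(G,Y)\ge\sqrt p/n^{O(1)}\ge p^{1/3}.
\]
Finally, $\log|G|\le5mn\log p$ and $\log\log|G|=O(j)$. By \eqref{eqp},
\[
(\log p)^2\gg lj\,mn\log p\gg l\log|G|\log\log|G|.
\]
Taking $l=k-k_0$ and using \eqref{eqKappa} with Lemma~\ref{lemKaz}(1) proves Theorem~\ref{thMain}(a) for $k\ge2k_0$.

\subsection{Two generators}

For the remaining values of $k$ it suffices to treat $k=2$. We use the embedding of B.~H.~Neumann and H.~Neumann~\cite{NN59}. Take $l=1$ above. Since $-1\in K$, the derived subgroup $G'$ contains $V$, and so it has bounded index.

The Schreier generators $X'$ of $G'$ form a bounded set with $\kappa(G',X')\ge\kappa(G,X)$. To see this, induce a representation of $G'$ to $G$ and consider a vector that is constant on the transversal. By a theorem of Nikolov and Segal~\cite{NS07}, each element of the derived subgroup of a boundedly generated finite group is a product of boundedly many commutators. So there is a bounded list $g_1,\dots,g_a$, containing $X$, such that each element of $X'$ is a product of $O(1)$ commutators $[g_s,g_t]$.

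Put $q=2^{a+2}$. In $G\wr C_q$, let $\tau$ generate $C_q$. Let $f\in G^q$ have entry $g_s$ in position $2^s$ for $1\le s\le a$, and entry $1$ elsewhere. Define $\tilde G=\gen{f,\tau}$.

The nonzero differences $2^s-2^t$ are distinct modulo $q$. So the commutator of two suitable shifts of $f$ equals $[g_s,g_t]$ in any chosen position and $1$ elsewhere. Hence $\tilde G$ contains $N=(G')^q$, with bounded index. Some ball $B$ of bounded radius meets every coset of $N$ and contains a copy of $X'$ in each position. Lemma~\ref{lemKaz}(4) gives $\kappa(N,B\cap N)\gg1$. Since $(B\cup N)^2=\tilde G$, parts (2) and (3) of that lemma give $\kappa(\tilde G,\{f,\tau\})\gg1$.

Now $\tilde G=V^q\rtimes\tilde\Gamma$ for a two-generator subgroup $\tilde\Gamma\le\Gamma\wr C_q$. This subgroup is transitive on positions, and the stabilizer of a position induces $\Gamma$ there. So two generators of $\tilde\Gamma$, together with $v_0$ in one position, generate $\tilde G$. The diameter for this set is at least $p^{1/3}$, by the same argument as before. As $\log|\tilde G|=O(\log|G|)$, this completes the proof of Theorem~\ref{thMain}(a), given Proposition~\ref{propSum}.

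\section{Exponential sums over tensor powers}\label{secSums}

We keep the notation of the previous section and choose the $z_a$ at random. There are $p^n$ vectors $u$, too many for a uniform tail bound to suffice. We sort them by a rank $r$, so that there are about $p^r$ vectors of rank $r$ and their orbits contain dissociated sets of size proportional to $rn\log n$.

\begin{lemma}\label{lemDiss}
Let $W\le\Q(i)^n$ have dimension $r\ge1$, and let $N=jrn/20$. There are $g_1,\dots,g_N\in H$ whose restrictions to $W$ are dissociated.
\end{lemma}
\begin{proof}
For $0\le t\le j$, let $\mathcal A_t$ be the set of tensor products whose first $t$ factors lie in $\{1,Q_1,Q_2,Q_3\}$ and whose other factors lie in $\{1,P_1,P_2,P_3\}$. Let $\Lambda_t$ be the $\Z[i]$-module spanned by their restrictions to $W$. Each $\mathcal A_t$ is a basis of the matrix algebra, so $\Lambda_t$ is free of rank $rn$. Since $P_a=\varpi Q_a-i$, we have
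\[
\varpi\Lambda_t\subseteq\Lambda_{t-1}\subseteq\Lambda_t.
\]
Thus $\Lambda_t/\Lambda_{t-1}$ is a vector space over $\Z[i]/\varpi=\F_2$, and we can choose a basis for it from $\mathcal A_t$. Concatenating these bases gives $\log_2|\Lambda_j:\Lambda_0|$ elements, none of which is in the $\Z[i]$-span of its predecessors on $W$. They are therefore dissociated on $W$, and it remains to bound the index.

The module $\Lambda_0$ is spanned by the restrictions of $\varpi^{\op{wt}(g)}g$ for $g\in\mathcal A_j$, where $\op{wt}(g)$ is the number of nonidentity factors. Put $a=j/10$. The number of $g$ with $\op{wt}(g)<a$ is at most
\[
30^a(1+3/30)^j\le1.6^j\le n/2.
\]
So the image of $\Lambda_0$ in $\Lambda_j/\varpi^a\Lambda_j$ has order at most $2^{an/2}$, while the whole module has order $2^{arn}$. Hence $\log_2|\Lambda_j:\Lambda_0|\ge arn/2=N$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propSum}]
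Let $0\ne u\in\F_p^n$. A \emph{relation} for $u$ is a matrix over $\Z[i]$ that is a signed sum of at most $n^3$ elements of $H$ and whose reduction annihilates $u$. Let $W_u\le\Q(i)^n$ be the common kernel of all relations, and call $r=\dim W_u$ the \emph{rank} of $u$.

Choose $n-r$ linearly independent rows of relations. Their entries have modulus $n^{O(1)}$, so any nonzero minor has norm at most $n^{O(n)}<p$. The rows therefore remain independent over $\F_p$, and $u$ lies in their $r$-dimensional common kernel. This shows that $r\ge1$. It also shows that the number of vectors of rank $r$ is at most
\[
n^{O(n^2)}p^r\le p^{r+1},
\]
where we used \eqref{eqp} and $m=n^2$.

Fix $u$ of rank $r$, and apply Lemma~\ref{lemDiss} to $W_u$. As $N\le n^3$, a $\{0,\pm1\}$-combination of $g_1,\dots,g_N$ that annihilates $u$ is a relation, and so vanishes on $W_u$. Hence $gg_1u,\dots,gg_Nu$ are dissociated for every $g\in H$.

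We now use Rudin's Riesz product argument~\cite{Rud60}. Let $z$ be a uniformly random row vector. For $|x|\le1$ we have $e^{x/2}\le\cosh\frac12+x\sinh\frac12$. Expanding the product and using dissociation,
\[
\E\exp\Big(\frac12\sum_{s=1}^N\Re e_p(zgg_su)\Big)\le\big(\cosh\tfrac12\big)^N\le e^{N/8}.
\]
Choose $z_1,\dots,z_{lm}$ independently and uniformly. Since
\[
lmN\phi(u)=\frac1{|H|}\sum_{g\in H}\sum_{a=1}^{lm}\sum_{s=1}^N\Re e_p(z_agg_su),
\]
Jensen's inequality gives $\E\exp(lmN\phi(u)/2)\le e^{lmN/8}$. By Markov's inequality and \eqref{eqp},
\[
\Pr(\phi(u)>1/2)\le e^{-lmN/8}=e^{-ljmnr/160}\le p^{-3r}.
\]
The probability that some $u$ fails is thus at most $\sum_{r\ge1}p^{1-2r}<1$.
\end{proof}

\end{document}
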